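# Ruling Sets in General Graphs: Distance Two Is Hard, Distance Four Is Easy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A β-ruling set is an independent set within distance β of every vertex. For every constant β ≥ 2, the known bounds on its randomized LOCAL complexity in general graphs were exponentially far apart: $O(\log^{1/\beta}n)$ and $\Omega(\log\log n/\log\log\log n)$. We close this exponential gap for every β ≠ 3, and the answer depends on β. A 4-ruling set of any graph can be computed with high probability in $\tilde O(\log^{5/3}\log n)$ rounds. A 2-ruling set requires $\Omega((\log n/\log\log n)^{1/5})$ rounds. If each individual vertex only has to be covered with probability 0.99, then the smallest distance achievable in $\mathrm{poly}(\log\log n)$ rounds is exactly 3.

## 1. Introduction

We work in the LOCAL model. The vertices of an $n$-vertex graph $G=(V,E)$ of maximum degree at most $\Delta$ have distinct identifiers and private randomness, and they know $n$ and $\Delta$. In each round they exchange unbounded messages with their neighbors. A *β-ruling set* is an independent set $S$ with $\mathrm{dist}(v,S)\le\beta$ for all $v\in V$. A 1-ruling set is a maximal independent set (MIS).

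We write $\Gamma_r(v)$ and $\Gamma_r(A)$ for the closed balls of radius $r$ in $G$ around a vertex or a set. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$, for any desired constant $c$.

### Previous results

An MIS can be computed in $O(\log n)$ rounds [1, 16] and in $O(\log\Delta)+\mathrm{poly}(\log\log n)$ rounds [10, 12]. Khoury and Schild [13] recently proved an $\Omega(\log n/\log\log n)$ lower bound, strengthening the classical bound of Kuhn, Moscibroda and Wattenhofer [15].

Kothapalli and Pemmaraju [14] asked whether $O(1)$-ruling sets can be computed much faster than an MIS. The best randomized bounds for β ≥ 2 were as follows.

* **Upper bounds.** A β-ruling set takes $O(\beta\log^{1/\beta}\Delta)+\mathrm{poly}(\log\log n)$ rounds [14, 7, 4, 10]. For unrestricted degrees this is $\mathrm{poly}(\log\log n)$ only when $\beta=\Omega(\log\log n/\log\log\log n)$. An $O(\log\log n)$-ruling set takes $O(\log\log n)$ rounds [9, 17].
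* **Lower bound.** For constant β, $\Omega(\log\log n/\log\log\log n)$ rounds are necessary [2], improving on [3].
* **Special graphs.** A 2-ruling set takes $\mathrm{poly}(\log\log n)$ rounds on trees and graphs of girth at least 7 [6], on graphs of low arboricity [5], and on graphs of low local independence [8].

Baumecker, Latypov, Maus and Uitto [5] highlight the exponential gap for general graphs and close it for sparse graphs.

### New results

**Theorem 1.** *There is a randomized LOCAL algorithm that w.h.p. computes a 4-ruling set of any $n$-vertex graph in $\tilde O(\log^{5/3}\log n)$ rounds.*

*More generally, for any $\delta\in(0,1)$ and constant $c$, in $O(\log(1/\delta))+\mathrm{poly}(\log\log n)$ rounds one can compute a set $S$ that is w.h.p. a 4-ruling set and satisfies*
$$\Pr[\mathrm{dist}(v,S)>3]\le\delta+n^{-c}\qquad\text{for every vertex }v.$$

This is an exponential improvement for every constant β ≥ 4, and it is within a polynomial of the lower bound of [2].

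**Theorem 2.** *For every sufficiently large integer $T$ there is a number $\Delta_T=2^{O(T^4\log T)}$ with the following property. Let $n\ge\Delta_T^{T+3}$, and consider any randomized LOCAL algorithm that outputs a vertex set $S$ within $T-2$ rounds. Then there are an $n$-vertex graph of maximum degree at most $\Delta_T$, an identifier assignment, and a vertex $v$ such that*
$$\Pr[S\text{ is independent and }\mathrm{dist}(v,S)\le2]=O\!\left(\frac{\log T}{T}\right).$$
*Consequently, computing a 2-ruling set with any constant success probability requires*
$$\Omega\left(\min\left\{\Big(\frac{\log\Delta}{\log\log\Delta}\Big)^{1/4},\ \Big(\frac{\log n}{\log\log n}\Big)^{1/5}\right\}\right)\ \text{rounds}.$$

This improves the previous lower bound exponentially. It shows that the running times in [5, 6] cannot be achieved on general graphs. The resulting picture for high-probability algorithms is:

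| Distance | Lower bound | Upper bound |
|---|---|---|
| β = 1 | $\tilde\Omega(\log n)$ [13] | $O(\log n)$ [1, 16] |
| β = 2 | $\tilde\Omega(\log^{1/5}n)$ **(new)** | $O(\log^{1/2}n)$ [7, 10] |
| β = 3 | $\tilde\Omega(\log\log n)$ [2] | $O(\log^{1/3}n)$ [7, 10] |
| constant β ≥ 4 | $\tilde\Omega(\log\log n)$ [2] | $\tilde O(\log^{5/3}\log n)$ **(new)** |

For β = 3, Theorem 1 covers each vertex with probability $1-2^{-(\log\log n)^a}$ in $\mathrm{poly}(\log\log n)$ rounds, for any constant $a$. We do not determine whether all vertices can be covered simultaneously at distance 3 in that time. The exact exponent for β = 2 also remains open.

Apart from Chernoff bounds, the proofs use one external result.

**Fact 3** (Ghaffari [10], with the shattering analysis of [12] and the deterministic algorithm of [11]). *On graphs with at most $n$ vertices and maximum degree at most $d$, an MIS can be computed w.h.p. in $O(\log d)+\mathrm{poly}(\log\log n)$ rounds. If $d\le\log^{O(1)}n$, then $\tilde O(\log^{5/3}\log n)$ rounds suffice.*

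## 2. The algorithm

The sampling step of Gfeller and Vicari [9] reduces degrees polynomially, but each application costs one unit of domination distance. We avoid this cost by grouping the vertices into clusters and reducing the number of *clusters* that a vertex sees. A vertex with many clusters within distance two can be covered immediately. Once those vertices are gone, clusters can be merged. Our separate treatment of light vertices follows the two-step degree drop of [5].

Let $\ell=\lceil C\log n\rceil$ for a sufficiently large constant $C$.

### 2.1 Clusterings and nets

A *clustering* of $U\subseteq V$ of *radius* $r$ is a partition of $U$ into clusters. Each cluster has its own center in $V$, known to its members and within distance $r$ of each of them. Distances are always measured in $G$, and all vertices of $G$ relay messages throughout. Clusters need not be connected or contain their centers.

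For $A\subseteq U$, let $\#A$ be the number of clusters that meet $A$. The *width* of the clustering is
$$\max_{v\in U}\#(\Gamma_1(v)\cap U).$$
Restricting a clustering to a subset increases neither its radius nor its width.

To form a *net*, choose in each cluster a maximal set of members with pairwise distances at least 3, and let $Y$ be the union of these sets. For constant radius, the centers can do this in $O(1)$ rounds. A net has two properties.

* **(N1)** Every vertex of $U$ is within distance 2 of a net point of its own cluster.
* **(N2)** If the width is at most $D$, then $|\Gamma_1(v)\cap Y|\le D$ for all $v\in U$.

Property (N1) follows from maximality. Property (N2) holds because $\Gamma_1(v)$ contains at most one net point of each cluster.

**Lemma 4.** *Let $D\ge\ell$, and let $Y\subseteq V$ satisfy $|\Gamma_1(y)\cap Y|\le D$ for all $y\in Y$. In $O(1)$ rounds one can compute an independent set $I\subseteq Y$ that w.h.p. meets any fixed set $A\subseteq Y$ with $|A|\ge\ell^3D$.*

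*Proof.* Sample each vertex of $Y$ independently with probability $\ell/D$. Give the sampled vertices independent uniform ranks in $[0,1]$, and let $I$ be the set of local minima in the sampled induced subgraph.

By Chernoff bounds, w.h.p. every closed neighborhood in this subgraph has at most $2\ell$ vertices, and at least $\ell^4/2$ vertices of $A$ are sampled. Fix such a sample. Its radius-2 balls have at most $4\ell^2$ vertices. We can therefore greedily find at least $\ell^2/8$ sampled vertices of $A$ whose closed neighborhoods in the subgraph are disjoint. These vertices join $I$ independently, each with probability at least $1/(2\ell)$. The probability that none joins is at most $e^{-\ell/16}$. ∎

**Lemma 5.** *Suppose $W\subseteq V$ has a clustering of constant radius and width at most $D$, where $D\ge\ell$. Let $q\ge\ell^3$. In $O(1)$ rounds one can compute an independent set $I\subseteq W$ such that, for any fixed $A\subseteq W$ with $\#A\ge qD$:*

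*(a) $\mathrm{dist}(A,I)\le1$ with probability at least $1-1/q$;*

*(b) $\mathrm{dist}(A,I)\le2$ w.h.p.*

*Proof.* Give the clusters independent uniform ranks. Call $w\in W$ *free* if its cluster has the smallest rank among the clusters meeting $\Gamma_1(w)\cap W$. Adjacent free vertices belong to the same cluster. Each center computes an MIS of the free vertices of its cluster. The union $I_1$ of these sets is independent and dominates all free vertices.

Next, restrict the clustering to $W'=W\setminus\Gamma_1(I_1)$ and form a net. By (N2), Lemma 4 applies to this net and gives a set $I_2$. Output the independent set $I=I_1\cup I_2$.

For (a), choose $w_1,\dots,w_M\in A$ in distinct clusters $C_1,\dots,C_M$, where $M\ge qD$. Let $\mathcal E_i$ be the event that $C_i$ has the smallest rank among $C_1,\dots,C_M$ and the clusters meeting $\Gamma_1(w_i)\cap W$. These events are disjoint, and each has probability at least $1/(M+D)$. On $\mathcal E_i$, the vertex $w_i$ is free and hence dominated by $I_1$. The failure probability is thus at most $D/(M+D)\le1/q$.

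For (b), condition on $I_1$ and suppose $\mathrm{dist}(A,I_1)>1$. Then $A\subseteq W'$. By (N1), at least $qD\ge\ell^3D$ net points lie within distance 2 of $A$. By Lemma 4, w.h.p. one of them belongs to $I_2$. ∎

### 2.2 Reducing the width

The algorithm maintains an independent set $S$, a set $U\subseteq V\setminus\Gamma_1(S)$ of active vertices, and a clustering of $U$. To *commit* an independent set $I\subseteq U$ means to add it to $S$ and delete $\Gamma_1(I)$ from $U$. This keeps $S$ independent.

A *phase* starts with a clustering of radius 2 and width at most $D=q^5$, where $q\ge\ell^7$. It has four steps.

1. **Remove vertices with many clusters within distance two.** Mark every $v\in U$ with $\#(\Gamma_2(v)\cap U)\ge q^6$. Apply Lemma 5 to $U$ with width bound $q^5$. Commit the result and delete the marked vertices from $U$. Let $U_1$ be the remaining set and $\mathcal P$ its clustering.

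2. **Remove vertices with light neighbors in many clusters.** Call $v\in U_1$ *light* if $\#(\Gamma_1(v)\cap U_1)\le q^3$, and *heavy* otherwise. Let $W$ be the set of light vertices. Mark every $v\in U_1$ with $\#(\Gamma_1(v)\cap W)\ge q^4$. Apply Lemma 5 to $W$ with width bound $q^3$. Commit the result and delete the marked vertices from $U$.

3. **Merge.** Sample each cluster of $\mathcal P$ independently with probability $\ell/q^3$. Every heavy vertex $v$ still in $U$ adopts the center of a sampled cluster of $\mathcal P$ that meets $\Gamma_1(v)$. Light vertices keep their centers.

4. **Restore the radius.** Form a net $Y$ of the new clustering. Mark every $v\in U$ with $|\Gamma_3(v)\cap Y|\ge2\ell^3q^4$. Apply Lemma 4 to $Y$ with bound $2q^4$. Commit the result and delete the marked vertices from $U$. Every remaining vertex adopts a point of $Y$ within distance 2 as its center.

**Lemma 6.** *A phase takes $O(1)$ rounds. W.h.p. it ends with a clustering of radius 2 and width at most $D^{9/10}$, every vertex marked in Step 1 is within distance 4 of $S$, and every other deleted vertex is within distance 3 of $S$. Moreover, each vertex marked in Step 1 is within distance 3 of $S$ with probability at least $1-1/q$.*

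*Proof.* All radii are constant, so each step takes $O(1)$ rounds. In every step, the marks are determined before that step's random choices. Deleted vertices that were not marked lie in $\Gamma_1(S)$.

For $v$ marked in Step 1, both claims follow from Lemma 5 with $A=\Gamma_2(v)\cap U$. For $v$ marked in Step 2, Lemma 5(b) with $A=\Gamma_1(v)\cap W$ gives distance at most 3.

In Step 3, the closed neighborhood of a heavy vertex meets more than $q^3$ clusters of $\mathcal P$. One of them is sampled except with probability $e^{-\ell}$. So w.h.p. the step is well defined and gives radius 3.

To bound the new width, fix a remaining vertex $v$. The light vertices in $\Gamma_1(v)$ use fewer than $q^4$ centers, because $v$ was not marked in Step 2. Each heavy vertex in $\Gamma_1(v)\cap U$ uses the center of a sampled cluster meeting $\Gamma_2(v)\cap U_1$. Fewer than $q^6$ clusters meet that set, because $v$ was not marked in Step 1. W.h.p. at most $2\ell q^3$ of them are sampled. The width after Step 3 is therefore at most
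$$q^4+2\ell q^3\le2q^4.$$

By (N2), Lemma 4 applies in Step 4. Taking $A=\Gamma_3(v)\cap Y$ shows that each vertex marked there is w.h.p. within distance 3 of $S$. The final centers exist by (N1). For a remaining vertex $v$, all centers used in $\Gamma_1(v)\cap U$ lie in $\Gamma_3(v)\cap Y$. Hence the final width is less than
$$2\ell^3q^4\le q^{9/2}=D^{9/10}.$$
A union bound over the vertices completes the proof. ∎

### 2.3 Proof of Theorem 1

Put $D_*=\max\{\ell^{35},\delta^{-5}\}$. Start with $S=\emptyset$, $U=V$, singleton clusters, and $D=n$. While $D>D_*$, run a phase and replace $D$ by $D^{9/10}$. This takes $O(\log\log n)$ rounds.

Then form a net $Y$ of the remaining clustering. By (N2), $G[Y]$ has maximum degree at most $D_*$. Compute an MIS of $G[Y]$ using Fact 3 and commit it. By (N1), all remaining vertices are now within distance 3 of $S$.

By Lemma 6 and a union bound over the phases, $S$ is w.h.p. a 4-ruling set. Outside an event of probability $n^{-c}$, a vertex can end at distance more than 3 only if it was marked in Step 1 of some phase. This happens to a given vertex at most once. Conditioned on any history in which the earlier phases succeed and the vertex is marked in Step 1, it ends at distance more than 3 with probability at most $1/q\le\delta$. This gives the per-vertex bound.

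The running time is $O(\log\log n)$ plus one MIS computation at degree $D_*$. Fact 3 gives both stated time bounds, taking $\delta=1/2$ for the first. ∎

## 3. The lower bound

The notation of this section is independent of Section 2.

We construct a vertex $v$ such that the selection probabilities in $\Gamma_2(v)$ sum to $o(1)$. A vertex must be selected rarely if it cannot rule out lying in a large clique of identical-looking vertices. Following the idea of Kuhn, Moscibroda and Wattenhofer [15], we prolong this uncertainty one round at a time by replacing missing neighbors with *decoys*. As in [13], our graphs consist of cliques arranged along a tree-like structure. The instances of [13] themselves have low local independence, so 2-ruling sets are easy on them.

At distance two, a decoy next to $v$ must be unlikely to be selected or even dominated. The difficulty is to arrange this without raising the degree to a power at every step, which would give only a doubly logarithmic bound. We therefore track separately the size of the cliques and the number of cliques a vertex sees. Decoys at distance two are suppressed by enlarging the cliques. This gives $v$ new neighbors in its own clique, called *fillers*, and a second gadget protects those.

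### 3.1 Systems

A *system* $N$ consists of the following finite data.

* A set $B$ of *positions* and a set $X$ of *types*.
* A set of *ports*. Each port $p$ has a nonempty *support* $A_p\subseteq B$ and an integer *arity* $k_p\ge2$.
* For each type $x$ and port $p$, a multiset $E_p(x)$ of types containing $x$. Either $E_p(x)=\{x\}$, and $p$ is *closed* at $x$, or $|E_p(x)|=k_p$, and $p$ is *open* at $x$. We require $E_p(y)=E_p(x)$ for every $y\in E_p(x)$.
* A probability distribution $\mu$ on $X\times B$.

An open port is a *loop* at $x$ if $E_p(x)$ consists of $k_p$ copies of $x$.

**Unfolding.** Each type $x$ defines a possibly infinite graph $G(N,x)$. Start with a root *cell* of type $x$. Whenever a cell of type $y$ has an open port $p$ and is not yet in a $p$-*bundle*, create $k_p-1$ new child cells. Their types are those of $E_p(y)$ with one copy of $y$ removed. The cell and these children form a $p$-bundle.

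Each cell has one vertex for each position in $B$. The edges are given by two rules:

* the vertices of each cell form a clique;
* in each $p$-bundle, all vertices with position in $A_p$ form a clique.

Seen from any cell of type $y$, this structure is a copy of $G(N,y)$. Note that a loop also leads to new cells, all of the same type.

**Indistinguishability.** Let $x\equiv_0\bar x$ for all types. Let $x\equiv_{t+1}\bar x$ if, for every port $p$, there is a bijection $E_p(x)\to E_p(\bar x)$ that maps each element to a $\equiv_t$-equivalent one. By induction, these are equivalence relations and $\equiv_{t+1}$ refines $\equiv_t$.

**Lemma 7.** *If $x\equiv_t\bar x$, then the subgraphs of $G(N,x)$ and $G(N,\bar x)$ induced by the cells of depth at most $t$ are isomorphic, by a map preserving the root cell, cells, ports and positions.*

*Proof.* We use induction on $t$, the case $t=0$ being clear. For each $p$, the multisets $E_p(x)$ and $E_p(\bar x)$ have equally many elements in each $\equiv_{t-1}$-class. This remains true after removing one copy of $x$ and of $\bar x$, since $x\equiv_{t-1}\bar x$. Match the children accordingly. The structure below a child of type $y$ is $G(N,y)$ without its $p$-branch. The inductive isomorphisms preserve ports, so they restrict to these structures. ∎

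**Cost.** A *weighting* is a map $\phi:X\times B\to[0,\infty)$. It assigns a weight to each vertex of each unfolding, according to its type and position. We write $\phi(x,A)=\sum_{b\in A}\phi(x,b)$. The weighting is *feasible* if, for all $x$ and $p$,
$$\phi(x,B)\le1\qquad\text{and}\qquad\sum_{y\in E_p(x)}\phi(y,A_p)\le1,$$
where the sum counts multiplicities. It is *$t$-local* if $\phi(x,\cdot)=\phi(\bar x,\cdot)$ whenever $x\equiv_t\bar x$.

Let $\phi_r(x,b)$ be the total weight of the radius-$r$ ball around position $b$ of the root cell of $G(N,x)$. Define
$$c_r^t(N)=\sup\left\{\mathbb E_{(x,b)\sim\mu}\,\phi_r(x,b)\ :\ \phi\text{ feasible and }t\text{-local}\right\}.$$
This quantity is nondecreasing in $t$. Our goal is a system of small degree with $c_2^T(N)=o(1)$.

We track three size parameters:
$$K(N)=1+\max_{b\in B}\sum_{p:\,b\in A_p}(k_p-1),\qquad Z(N)=\sum_p(k_p-1),\qquad C(N)=\max_{x\in X}\sum_{p\text{ closed at }x}(k_p-1).$$
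Every closed neighborhood meets at most $K(N)$ cells, so all degrees are less than $K(N)|B|$.

### 3.2 A product that gains one round

Let $N,H,L$ be systems, where $L$ has a single position. We define a system $N'=N[H,L]$. The system $H$ will protect the decoys, and $L$ will protect the fillers.

Number the positions of $H$ from $0$, and write them in binary with $\lceil\log_2|B_H|\rceil$ bits. For each bit and each of its two values, take the set of positions having that value in that bit. This gives a family $\mathcal J$ of $s=2\lceil\log_2|B_H|\rceil$ nonempty sets such that
$$B_H\setminus\{j\}=\bigcup_{J\in\mathcal J:\ j\notin J}J\qquad\text{for every }j\in B_H.\tag{1}$$

**Positions.** The position set is $B_H\times B_N$. We call $\{j\}\times B_N$ *slot $j$*.

**Ports.** There are three kinds.

| Port | Indices | Support | Arity |
|---|---|---|---|
| $N$-port $(j,p)$ | $j\in B_H$, port $p$ of $N$ | $\{j\}\times A_p$ | $k_p$ |
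| $H$-port $h$ | port $h$ of $H$ | $A_h\times B_N$ | $k_h$ |
| $L$-port $(J,\lambda)$ | $J\in\mathcal J$, port $\lambda$ of $L$ | $J\times B_N$ | $k_\lambda$ |

**Types.** For all $x\in X_N$, $y\in X_H$ and $z\in X_L$, there is a *real* type $R(x,y,z;j)$ for each $j\in B_H$. There is also a *decoy* type $F(x,y,z;p)$ for each port $p$ closed at $x$.

**Bundles.**

1. If $p$ is open at $x$, then port $(j,p)$ at $R(x,y,z;j)$ has the multiset $\{R(x',y,z;j):x'\in E_p(x)\}$.
2. If $p$ is closed at $x$, then for each $j$, one copy of $R(x,y,z;j)$ and $k_p-1$ copies of $F(x,y,z;p)$ form the multiset of port $(j,p)$ at both of these types.
3. In all other cases an $N$-port is a loop.
4. Port $h$ at $F(x,y,z;p)$ has the multiset $\{F(x,y',z;p):y'\in E_h(y)\}$. All $H$-ports are closed at real types.
5. If $j\notin J$, then port $(J,\lambda)$ at $R(x,y,z;j)$ has the multiset $\{R(x,y,z';j):z'\in E_\lambda(z)\}$. In all other cases an $L$-port is closed.

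In each rule, all members of a multiset receive that same multiset, as required. In rules 4 and 5, a port that is closed in the factor stays closed.

**Distribution.** Draw $(x,b)\sim\mu_N$, $(y,j)\sim\mu_H$ and $z\sim\mu_L$ independently. Return the type $R(x,y,z;j)$ and the position $(j,b)$.

Every $N$-port is open at every type. The definitions therefore give
$$\begin{aligned}K(N')&\le K(N)+K(H)+sK(L),\\ Z(N')&=|B_H|\,Z(N)+Z(H)+sZ(L),\\ C(N')&\le Z(H)+sZ(L).\end{aligned}\tag{2}$$

The next lemma says that information about $x$ arrives one round later in $N'$ than in $N$. We use the convention that all types are $\equiv_{-1}$-equivalent.

**Lemma 8.** *Let $t\ge0$. Suppose $x\equiv_{t-1}\bar x$, $y\equiv_t\bar y$ and $z\equiv_t\bar z$. Then*
$$R(x,y,z;j)\equiv_tR(\bar x,\bar y,\bar z;j)\qquad\text{and}\qquad F(x,y,z;p)\equiv_tF(\bar x,\bar y,\bar z;p)$$
*for every $j$ and every $p$ closed at both $x$ and $\bar x$.*

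*Proof.* We prove both statements together by induction. The case $t=0$ is trivial. Let $t\ge1$. By induction, each displayed pair is $\equiv_{t-1}$-equivalent. This supplies the required bijection for the loops of rule 3, for the ports declared closed in rules 4 and 5, and for rule 2 at decoy types.

For an $H$-port at a decoy type, take the bijection $E_h(y)\to E_h(\bar y)$ given by $y\equiv_t\bar y$. By induction it matches $\equiv_{t-1}$-equivalent decoy types. The remaining $L$-ports are handled in the same way, using $z\equiv_t\bar z$.

It remains to treat port $(j,p)$ at the two real types. Both multisets have $k_p$ elements, whether or not $p$ is open in $N$. If $t=1$, any bijection works. If $t\ge2$, then $x\equiv_{t-1}\bar x$ gives a bijection $E_p(x)\to E_p(\bar x)$ respecting $\equiv_{t-2}$. In particular, $p$ is open at both types or closed at both. If it is open, use this bijection and the induction hypothesis. If it is closed, match real type with real type and decoys with decoys. ∎

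**Lemma 9.** *Let $0\le t<T$. Write $K=K(N)$, $C=C(N)$, $\eta_r=c_r^T(H)$ and $\theta_r=c_r^T(L)$. Then*
$$c_0^{t+1}(N')\le c_0^t(N),\tag{3}$$
$$c_1^{t+1}(N')\le c_1^t(N)+s\theta_0+K\eta_0,\tag{4}$$
$$c_2^{t+1}(N')\le c_2^t(N)+s\theta_1+2Ks\theta_0+K\eta_1+K(K+C)\eta_0.\tag{5}$$

*Proof.* Let $\phi$ be a feasible $(t+1)$-local weighting of $N'$. Fixing the variables that do not appear on the left, define
$$\begin{aligned}\alpha(x,b)&=\phi\big(R(x,y,z;j),(j,b)\big),\\ \psi(y,j)&=\phi\big(F(x,y,z;p),\{j\}\times B_N\big),\\ \chi^J(z)&=\phi\big(R(x,y,z;j),J\times B_N\big)\qquad(j\notin J).\end{aligned}$$
These are weightings of $N$, $H$ and $L$, respectively. They are feasible by the cell constraints of $N'$ and rules 1, 4 and 5. By Lemma 8, $\alpha$ is $t$-local, while $\psi$ and $\chi^J$ are $(t+1)$-local and hence $T$-local.

Draw $x,b,y,j,z$ as in the definition of $\mu_{N'}$. Let $v$ be position $(j,b)$ of the root cell of $G(N',R(x,y,z;j))$. We name three kinds of vertices.

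* A *core cell* is a cell reached from the root using only bundles of rule 1. Its vertices in slot $j$ are *core vertices*. The core vertices induce a copy of $G(N,x)$, weighted by $\alpha$.
* The other vertices of a core cell are its *fillers*.
* A child of a core cell in a bundle of rule 2 is an *attached decoy cell*. Its vertices in slot $j$ are its *decoys*. Each core cell has at most $C$ attached decoy cells.

Condition on $(x,b)$. This determines the tree of core cells and attached decoy cells, together with their $N$-types and ports. The variables $(y,j)$ and $z$ remain independent with their original distributions. Two bounds follow:

* **(A)** The fillers of any given core cell have expected total weight at most $s\theta_0$. Indeed, by (1) their weight is at most $\sum_{J\not\ni j}\chi^J(z)$.
* **(B)** The decoys of any given attached decoy cell have expected total weight at most $\eta_0$. Indeed, their weight is $\psi(y,j)$.

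At a core cell, every $H$-port is closed, and so is every $L$-port whose support meets slot $j$. Hence the neighbors of a core vertex are core vertices, fillers of its cell, and decoys attached to its cell.

Inequality (3) holds because $v$ has weight $\alpha(x,b)$. The ball $\Gamma_1(v)$ consists of the radius-1 ball in the core, the fillers of the root, and decoys in at most $K$ cells. With (A) and (B), this gives (4).

For (5), write $\Gamma_2(v)=\bigcup_{w\in\Gamma_1(v)}\Gamma_1(w)$ and split according to the kind of $w$.

*Core vertices $w$, including $v$.* These lie in at most $K$ cells. Their closed neighborhoods are covered by the radius-2 ball in the core, the fillers of those cells, and the decoys in at most $KC$ attached cells. The expected weight is at most
$$c_2^t(N)+Ks\theta_0+KC\eta_0.$$
This count includes all of $\Gamma_1(v)$, and in particular the whole root cell.

*Fillers $w$ of the root.* Their neighbors through $L$-ports have total weight at most $\sum_{J\not\ni j}\chi^J_1(z)$, whose expectation is at most $s\theta_1$.

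Their $N$-ports have the form $(j',p)$ with $j'\ne j$, so they are loops. The vertices reached through these ports occupy filler positions in cells of the root's type. Each position $(j',a)$ is reached in $\sum_{p:\,a\in A_p}(k_p-1)\le K$ cells. Their total weight is therefore at most $K$ times the weight of the root's fillers. By (A), this case adds at most
$$s\theta_1+Ks\theta_0.$$

*Decoys $w$.* These lie in at most $K$ cells attached to the root. Fix one such cell, of type $F(x,y,z;p)$. The cell itself, together with the neighbors of its slot $j$ through $H$-ports, has weight $\psi_1(y,j)$. The expectation of this is at most $\eta_1$.

Neighbors through port $(j,p)$ lie in a bundle clique containing $v$, so they have already been counted. Every other $N$-port meeting slot $j$ is a loop. As in the previous case, these loops contribute at most $K\psi(y,j)$, whose expectation is at most $K\eta_0$. All $L$-ports are closed. Summing over the cells, this case adds at most
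$$K\eta_1+K^2\eta_0.$$

The three contributions sum to (5). ∎

### 3.3 Two gadgets

We start from two elementary systems.

$\mathrm{Crowd}(m,k)$ has $m$ positions, one port with full support and arity $k$, and one type, at which the port is a loop. Its distribution is uniform over the positions. Feasibility forces a cell to have weight at most $1/k$. Thus, for every $t$,
$$c_0^t(\mathrm{Crowd}(m,k))\le\frac1{mk}.$$

$\mathrm{Seed}(m,k)$ is obtained by adding a second type, at which the port is closed. Its distribution picks this second type and a uniform position. The unfolding of this type is a single cell. A 0-local weighting treats the two types identically, so for every $r$,
$$c_0^0(\mathrm{Seed}(m,k))\le\frac1{mk},\qquad c_r^0(\mathrm{Seed}(m,k))\le\frac1k.$$
Both systems have $K=k$ and $C\le Z=k-1$.

**Lemma 10 (filler gadget).** *For integers $T\ge1$ and $k,f\ge2$, there is a one-position system $L(k,f)$ with*
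$$c_0^T\le\frac1k,\qquad c_1^T\le\frac1k+\frac Tf,\qquad Z<K\le k(f+1)^T.$$

*Proof.* Let $L_0=\mathrm{Seed}(1,k)$ and
$$L_{t+1}=L_t\big[\mathrm{Crowd}(1,fK(L_t)),\ \mathrm{Crowd}(1,2)\big].$$
Every $L_t$ has one position, so $Z(L_t)=K(L_t)-1$. In each product $s=0$. By (2), each step multiplies $K$ by at most $f+1$. By (3) and (4), it does not increase $c_0$ and increases $c_1$ by at most $1/f$. Take $L_T$. ∎

Lemma 10 is essentially the MIS lower bound of [15]. The next gadget achieves much smaller costs relative to $K$. Its parameter $m$ reduces $c_0$ without affecting the bounds on $K$ or $Z$.

**Lemma 11 (decoy gadget).** *Let $T,m\ge1$ and $k\ge16$ be integers, and put $\sigma=2\lceil\log_2k\rceil$. There is a system $H(m,k)$ with $mk^T$ positions and*
$$c_0^T\le\frac1{mk},\qquad c_1^T\le\frac{4T^2\sigma}{k},\qquad K\le2T\sigma k,\qquad Z\le k^{2T+1}.$$

*Proof.* Let $H_0=\mathrm{Seed}(m,k)$ and
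$$H_{t+1}=H_t\big[\mathrm{Crowd}(k,k),\ \mathrm{Crowd}(1,k)\big].$$
Each product has $s=\sigma$ and multiplies the number of positions by $k$. By (2), for $t\le T$,
$$K(H_t)\le k+t(1+\sigma)k\le2T\sigma k.$$
Since $1+\sigma\le k$, we also have $Z(H_{t+1})\le kZ(H_t)+k^2$, which gives $Z(H_t)\le k^{2t+1}$.

The bound on $c_0$ follows from (3). By (4), each step increases $c_1$ by at most $\sigma/k+K(H_t)/k^2$. Therefore
$$c_1^T(H_T)\le\frac{1+T\sigma+2T^2\sigma}{k}\le\frac{4T^2\sigma}{k}.$$
Take $H_T$. ∎

### 3.4 The hard system

**Proposition 12.** *For every sufficiently large $T$, there is a system $N$ with*
$$c_2^T(N)=O\!\left(\frac{\log T}{T}\right)\qquad\text{and}\qquad K(N)\,|B_N|\le2^{O(T^4\log T)}.$$

*Proof.* Put
$$f=T^6,\qquad g=T^{7T},\qquad Q=g^{3T^2}.$$
We construct systems $N_0,\dots,N_T$ satisfying
$$K(N_t)\le g^{t+1},\qquad C(N_t)\le Q,\qquad|B_{N_t}|\le Q^{2t}.\tag{6}$$
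Start with $N_0=\mathrm{Seed}(1,g)$. It satisfies (6) and has $c_2^0(N_0)\le1/g$.

For $t<T$, let $\kappa=g^{t+1}$ and $k=f\kappa$, and define
$$H=H(Q,k),\qquad L=L(k,f),\qquad N_{t+1}=N_t[H,L].$$
We have $k\le g^{T+1}$ and $|B_H|=Qk^T\le Q^2$. Hence the parameter $\sigma$ of Lemma 11 and the parameter $s$ of this product satisfy
$$\sigma=O(T^2\log T),\qquad s=O(T^3\log T),$$
with absolute implied constants. For large $T$, (2) gives
$$K(N_{t+1})\le\kappa+2T\sigma k+sk(f+1)^T\le\kappa\,T^{6T+11}\le\kappa g,$$
$$C(N_{t+1})\le k^{2T+1}+sk(f+1)^T\le g^{(T+1)(2T+1)}+g^{T+1}\le Q.$$
The number of positions grows by a factor of at most $Q^2$. This proves (6).

By (5) and Lemmas 10 and 11,
$$c_2^{t+1}(N_{t+1})-c_2^t(N_t)\le s\Big(\frac1k+\frac Tf\Big)+\frac{2\kappa s}{k}+\frac{4\kappa T^2\sigma}{k}+\frac{\kappa(\kappa+Q)}{Qk}.$$
Since $\kappa/k=1/f=T^{-6}$ and $\kappa\le Q$, the right side is $O(T^{-2}\log T)$. Summing over $t$ gives $c_2^T(N_T)=O(T^{-1}\log T)$.

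Finally, (6) gives $K(N_T)|B_{N_T}|\le Q^{2T+1}=2^{O(T^4\log T)}$. Take $N=N_T$. ∎

### 3.5 Proof of Theorem 2

Take $N$ from Proposition 12 and put $\Delta_T=K(N)|B_N|$. Supports are nonempty, so $Z(N)+1\le\Delta_T$.

For each type $x$, let $G_x$ be the subgraph of $G(N,x)$ induced by the cells of depth at most $T+2$. Its maximum degree is at most $\Delta_T$. Each cell has at most $Z(N)$ children, so the number of vertices is at most
$$|B_N|\,(Z(N)+1)^{T+2}\le\Delta_T^{T+3}.$$
Add isolated vertices until $G_x$ has exactly $n$ vertices.

Run the given algorithm on $G_x$, with identifiers given by a uniformly random permutation of $\{1,\dots,n\}$. Add one round in which every selected vertex with a selected neighbor withdraws. The resulting set $S'$ is always independent, and $S'=S$ whenever $S$ is independent.

The probability that a vertex belongs to $S'$ depends only on the isomorphism type of its rooted radius-$T$ ball. This holds even if vertices initially know their neighbors' identifiers. Define
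$$\phi(x,b)=\Pr[\text{position }b\text{ of the root cell of }G_x\text{ belongs to }S'].$$
Every edge lies within a cell or a bundle, so Lemma 7 shows that $\phi$ is $T$-local.

Consider a vertex of $G_x$ at position $a$ in a cell of type $y$ and depth at most 2. Its radius-$T$ ball is isomorphic to that of position $a$ of the root of $G_y$. It therefore belongs to $S'$ with probability exactly $\phi(y,a)$. An independent set contains at most one vertex of each clique. Applying this to the root cell and the root's bundles in every $G_x$ shows that $\phi$ is feasible.

By Proposition 12, some pair $(x,b)$ has $\phi_2(x,b)=O(T^{-1}\log T)$. Let $v$ be position $b$ of the root of $G_x$. The ball $\Gamma_2(v)$ lies in cells of depth at most 2, so a union bound gives
$$\Pr[S\text{ is independent and }\mathrm{dist}(v,S)\le2]\le\Pr[S'\cap\Gamma_2(v)\ne\emptyset]\le\phi_2(x,b)=O\!\left(\frac{\log T}{T}\right).$$
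By averaging, the same bound holds for some fixed identifier assignment.

Given $n$ and $\Delta$, the conditions $\Delta_T\le\Delta$ and $\Delta_T^{T+3}\le n$ hold whenever $T^4\log T\le\varepsilon\log\Delta$ and $T^5\log T\le\varepsilon\log n$, for a small absolute constant $\varepsilon>0$. Choosing the largest such $T$ gives the stated round lower bound. ∎
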